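# Julia sets are nowhere quasiconformally equivalent to Kleinian carpets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove: if the limit set of a finitely generated Kleinian group is a Sierpiński carpet, then no open piece of it is quasiconformally equivalent to an open piece of a rational Julia set. For a geometrically finite group, the same holds whenever the limit set contains a carpet and is not the whole sphere. Nothing is assumed about the rational map. In particular, a convex cocompact limit set other than the sphere can be quasiconformally equivalent to a Julia set only if its conformal dimension is at most one.

## 1 Introduction

A rational map $f$ of degree at least two has a *Julia set* $J=J(f)$. A *Kleinian group* $\Gamma$, that is, a discrete group of Möbius transformations, has a *limit set* $\Lambda=\Lambda(\Gamma)$. All Kleinian groups below are finitely generated. We call $J$ and $\Lambda$ *equivalent* if a quasiconformal homeomorphism of the sphere $\widehat{\mathbb C}$ carries one onto the other. We call them *locally equivalent* if there are an open set $O$ meeting $J$ and a quasiconformal embedding $h:O\to\widehat{\mathbb C}$ with $h^{-1}(\Lambda)=J\cap O$. A *carpet* is a set homeomorphic to the standard Sierpiński carpet.

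Lodge, Lyubich, Merenkov and Mukherjee [LLMM] conjectured that a connected Julia set is never equivalent to a limit set unless it is homeomorphic to a circle or a sphere. Luo and Zhang [LZ] proved this for the Apollonian gasket, and for quadratic maps and geometrically finite gaskets. There are exceptions, however. Luo, Mj and Mukherjee [LMM] showed that $J(z^2-3/4)$ is equivalent to a limit set. Luo and Ntalampekos [LN] found locally equivalent gaskets, and expressed the expectation that carpets are never locally equivalent.

We confirm this expectation for all maps and all groups.

**Theorem 1.1.** *If the limit set of a finitely generated Kleinian group is a carpet, then it is not locally equivalent to the Julia set of any rational map.*

For geometrically finite groups, one carpet anywhere in the limit set is enough.

**Theorem 1.2.** *Let $\Gamma$ be geometrically finite, with $\Lambda\ne\widehat{\mathbb C}$. If $\Lambda$ contains a carpet, then it is not locally equivalent to the Julia set of any rational map.*

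**Corollary 1.3.** *Let $\Gamma$ be convex cocompact, with $\Lambda\neq\widehat{\mathbb C}$. If $\Lambda$ is locally equivalent to a Julia set, then its Ahlfors regular conformal dimension is at most one.*

Global non-equivalence of carpets was proved for postcritically finite maps by Bonk, Lyubich and Merenkov [BLM], and for semi-hyperbolic maps by Qiu, Yang and Zeng [QYZ]. For convex cocompact groups it follows from Merenkov's rigidity theorem [Me1]. Local non-equivalence was proved recently by Merenkov [Me2], for a convex cocompact group and a postcritically finite map. In these results the limit set is itself a carpet. Our theorems allow recurrent critical points and cusps, and Theorem 1.1 allows degenerate ends. They do not cover a geometrically infinite group whose limit set merely contains a carpet.

One step in the proof of Theorem 1.2 echoes Pilgrim's study of Jordan curves in Julia sets [P]. He follows a curve under backward iteration and records when its inside and outside are exchanged. Montel's theorem then shows that a side which remains trapped lies in the Fatou set. We apply Montel's theorem to curves which stay small under forward iteration, since these never exchange their sides. The rigidity of Kleinian carpets will produce such curves, whereas no Julia set contains them. This is what lets us treat a carpet which may wander under $f$ and need not touch any Fatou component.

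Section 2 collects background and locates the carpets inside a limit set. Section 3 shows that local quasiconformal maps between them are Möbius. It uses the theorem of Bonk, Kleiner and Merenkov [BKM] and a blow-up argument; the convex cocompact case is due to Merenkov [Me1]. Section 4 contains the proofs of the theorems, and Section 5 gives examples.

## 2 Background

We use the spherical metric unless other coordinates are specified. For the basic facts of rational dynamics, see [Mi].

### 2.1 Small curves and Montel's theorem

**Proposition 2.1 (Small curves).** *For every rational map $f$ there is an $\varepsilon>0$ such that every Jordan curve $S\subset J(f)$ has an image $f^n(S)$, $n\ge0$, of diameter at least $\varepsilon$.*

**Proof:** Let $\ell\ge1$ be a Lipschitz constant for $f$. Choose $\varepsilon$ so that $2\ell\varepsilon<1$, and so that each of the finitely many periodic Fatou components has diameter greater than $2\varepsilon$.

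Suppose that each $f^n(S)$ lies in a closed round disc $B_n$ of radius $\varepsilon$. Let $\Delta$ be the side of $S$ contained in $B_0$. We claim that $f^n(\Delta)\subset B_n$ for all $n$. If this holds for $n$, then the open set $f^{n+1}(\Delta)$ has diameter less than $1$, and its boundary lies in $f^{n+1}(S)$. The complement of $B_{n+1}$ is connected, misses this boundary, and has diameter greater than $1$. It therefore misses $f^{n+1}(\Delta)$, which proves the claim.

By Montel's theorem, $\Delta$ lies in the Fatou set. Since $\partial\Delta\subset J$, it is a Fatou component. None of its images is large enough to be periodic, contrary to Sullivan's theorem [S]. ∎

### 2.2 Solid sets

Call a set $Z$ with at least two points *solid* if $Z-C$ is connected for every countable $C$. Then $Z$ is uncountable, and each $Z-C$ is solid and dense in $Z$. The image of a solid set under a continuous map with countable fibers is solid.

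Carpets are solid. Indeed, each square in the construction of the standard carpet is crossed by uncountably many horizontal and vertical segments lying in the carpet. Those which miss a given countable set have a connected dense union. We also use two evident properties: a carpet is a finite union of arbitrarily small carpets, and each of its points has arbitrarily small neighborhoods which are carpets.

By Whyburn's theorem [W], a closed nowhere dense subset of the sphere is a carpet if and only if its complementary components are infinitely many Jordan domains with disjoint closures and diameters tending to zero.

### 2.3 Kleinian groups

By Selberg's lemma we may pass to a torsion-free subgroup of finite index, which has the same limit set. If $H$ is torsion-free and geometrically finite, $N_H$ denotes the compact manifold with interior $\mathbb H^3/H$.

A *packing* is a limit set whose complement consists of infinitely many disjoint open round discs. These are the *discs* of the packing. Their closures may touch. We need the following known results.

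**(K1)** The components of $\widehat{\mathbb C}-\Lambda$ form finitely many orbits, and the quotient of each by its stabilizer has finite type [Ah]. If $\Lambda\ne\widehat{\mathbb C}$, then $\Lambda$ has area zero [Ag, CG, Ca].

**(K2)** Let $P$ be the complement of at least three disjoint open round discs, and suppose $P$ has area zero. A quasiconformal homeomorphism of the sphere which carries $P$ to another such complement agrees on $P$ with a Möbius transformation [BKM, Theorem 1.1].

**(K3)** Suppose that a family of uniform quasicircles bounds disjoint closed Jordan regions. Suppose also that the distance between any two is at least a fixed multiple of the smaller diameter. Then one quasiconformal map of the sphere makes them all round [B, Theorem 1.1].

**(K4)** If $\Gamma$ is geometrically finite and $\Lambda\ne\widehat{\mathbb C}$, then every finitely generated subgroup is geometrically finite (Thurston; see [Mo]).

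In the last two statements, $H$ is torsion-free, non-elementary and geometrically finite, with $\Lambda(H)\ne\widehat{\mathbb C}$.

**(K5)** The manifold $N_H$ is also uniformized by a geometrically finite group $\hat H\cong H$ without rank one cusps (Thurston; see [Mo]). There is an equivariant continuous surjection $\pi:\Lambda(\hat H)\to\Lambda(H)$ which is two-to-one over rank one parabolic points and injective elsewhere [F].

**(K6)** If $N_H$ has incompressible boundary and no essential annulus, then $H$ is quasiconformally conjugate to a group whose limit set is a packing. Its discs touch only at rank one parabolic points ([Mc, Corollary 4.3]; see [LZ, §2]). In particular, $\Lambda(\hat H)$ is then a carpet.

### 2.4 Round models

Let $P$ be a nowhere dense set whose complement consists of infinitely many disjoint round discs. Only finitely many Möbius transformations preserve each of three given discs. A transformation preserving every disc fixes $P$ pointwise. Hence there is a finite set of discs such that only the identity preserves each of them. In particular, the group $\operatorname{Aut}(P)$ of Möbius transformations preserving $P$ is discrete.

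**Proposition 2.2 (Round carpets).** *If $\Lambda(\Gamma)$ is a carpet, then a quasiconformal map of the sphere carries it onto a packing.*

**Proof:** By (K1), the stabilizer $\Gamma_D$ of a complementary component $D$ is finitely generated, and its limit set is the Jordan curve $\partial D$. It is therefore quasi-Fuchsian [Ma]. There are finitely many orbits of components, so the curves $\partial D$ are uniform quasicircles.

Suppose the separation condition in (K3) fails along pairs $D_j,D_j'$. Then there are geodesic segments in $\mathbb H^3$, with lengths tending to infinity, which lie within distance one of the convex hulls of both $\partial D_j$ and $\partial D_j'$. Applying elements of $\Gamma$ and passing to a subsequence, we may assume $D_j=D$.

Put a cusp of $\Gamma_D$, if there is one, at $\infty$. Then $D_j'$ is a bounded uniform quasidisc, disjoint from its image under a fixed translation. Its Euclidean diameter is thus bounded, and so is the height of its hull. So the segments do not go far into the cusps of $\Gamma_D$, and we may move their midpoints into a compact set by elements of $\Gamma_D$.

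The spherical diameters of the $D_j'$ are now bounded below, so $D'_j=D'$ along a subsequence. The segments accumulate on a geodesic whose endpoints lie in $\partial D\cap\partial D'$. This is impossible in a carpet.

Thus (K3) gives a quasiconformal map $w$ which makes all the components round. By (K1) and (K2), $w\Gamma w^{-1}$ agrees on $P=w(\Lambda)$ with a subgroup of $\operatorname{Aut}(P)$. This subgroup is finitely generated and discrete. All its orbits in $P$ are dense in $P$, so its limit set is $P$. ∎

### 2.5 Blocks

The next proposition uses the classical hierarchy of a 3-manifold along discs and annuli. Compare the hierarchies of hyperbolic groups used in [CM].

**Proposition 2.3 (Blocks).** *Let $\Gamma$ be torsion-free and geometrically finite. Suppose that $\Lambda\ne\widehat{\mathbb C}$ and that $\Lambda$ contains a solid set. Then there is a nonempty, countable, $\Gamma$-invariant family of subsets of $\Lambda$, called blocks, with these properties.*

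1. *Every solid subset of $\Lambda$ lies in a block. Distinct blocks have countable intersection.*
2. *Every block is the limit set of a geometrically finite subgroup, which is quasiconformally conjugate to a group whose limit set is a packing.*
3. *Every block is solid, and is a finite union of solid sets of arbitrarily small diameter. Each of its points, other than parabolic points, has arbitrarily small solid neighborhoods in the block.*
4. *For each $\delta>0$, only finitely many blocks have diameter greater than $\delta$.*

**Proof:** Call a finitely generated subgroup $H$ *terminal* if it is elementary, or if $N_H$ has incompressible boundary and no essential annulus. Suppose $H$ is not terminal. Cut $N_H$ along a compressing disc or, if there is none, along an essential annulus. Call this surface $\Sigma$. The fundamental groups of the one or two pieces are the *children* of $H$. They are proper subgroups, geometrically finite by (K4), and their manifolds are the pieces.

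**Step 1.** *A solid set $Z\subset\Lambda(H)$ lies in an $H$-translate of the limit set of a child. Distinct translates have countable intersection.*

Use the group $\hat H$ of (K5). Delete the parabolic points from $Z$ and lift the rest by $\pi$. This gives a solid set $\hat Z\subset\Lambda(\hat H)$.

The lifts of $\Sigma$ cut $\mathbb H^3$ and the domain of discontinuity of $\hat H$ into regions, which are the vertices of a tree. We use the standard description of this decomposition for a geometrically finite group; see [Ma, Chapter VII].

- Each lift has trivial or cyclic stabilizer, and accumulates at no more than two limit points.
- The diameters of the lifts in the closed ball tend to zero.
- The limit points at which a region accumulates form the limit set of its stabilizer, which is a conjugate of a child.

Since $\hat Z$ is solid, it lies in the closure of exactly one side of each lift. Orient each edge of the tree toward that side. An infinite directed ray would give nested sides shrinking to a point, which is impossible. So all edges at some vertex point toward it, and $\hat Z$ lies in the limit set of its stabilizer. The limit sets belonging to two different vertices are separated by a lift, so they share at most two points. Applying $\pi$ proves both assertions.

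**Step 2.** *Repeated passage to children, starting from $\Gamma$, ends after finitely many steps.*

Cutting along a disc lowers the rank of the fundamental group. An infinite process would therefore give pieces $N_1\supset N_2\supset\cdots$ with incompressible boundary and strictly decreasing fundamental groups. Push each into the interior of the preceding one. Their boundary components are then disjoint closed incompressible surfaces in $N_\Gamma$.

By the Kneser–Haken finiteness theorem [J, Chapter III], any finite collection of these surfaces has only a bounded number of complementary components which are not products. So for some $i$, every component of $N_i-\operatorname{int}N_{i+1}$ is a product. By construction each such component meets $\partial N_i$, and so it is a collar. Hence $\pi_1(N_{i+1})=\pi_1(N_i)$, a contradiction.

**Step 3.** Define the blocks to be the $\Gamma$-translates of the limit sets of the finitely many non-elementary terminal groups obtained. Property 1 follows from Step 1 by induction, and it shows that a block exists. Property 2 is (K6).

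For a non-elementary terminal group $H$, the map $\pi$ sends a carpet onto $\Lambda(H)$. It has finite fibers and is injective over non-parabolic points. This gives Property 3.

Finally, if $\gamma\Lambda(H)$ has diameter greater than $\delta$, its hull meets a compact set $K\subset\mathbb H^3$ depending only on $\delta$. On $\gamma^{-1}K$ the injectivity radius of $\Gamma$, and hence that of $H$, is bounded below. The points in the hull of $\Lambda(H)$ satisfying this bound form a compact set modulo $H$. So there are only finitely many such cosets $\gamma H$, which proves Property 4. ∎

## 3 Local maps between packings

### 3.1 Local rigidity

**Convention:** In this subsection, $P$ and $P'$ are packings, the limit sets of groups $H$ and $H'$. The groups may be geometrically infinite.

**Notation:**

- Each disc of $P$ spans a plane in $\mathbb H^3$. Let $\mathcal D_R(o)$ be the finite set of discs whose planes pass within distance $R$ of the point $o$.
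- Let $X_R$ be the set of points $o$ for which $\mathcal D_R(o)$ has at least three elements.
- A *local map* at $x\in P$ is a quasiconformal embedding $\phi$ of a round disc $B\ni x$ with $\phi^{-1}(P')=B\cap P$.
- If a disc $D$ of $P$ meets $B$, then $D\cap B$ is connected. Its image lies in one disc of $P'$, which we denote by $\phi_*(D)$.

**Proposition 3.1 (Three planes).** *The image of $X_R$ in $\mathbb H^3/H$ is bounded.*

**Proof:** Let $o_j\in X_R$. By (K1), after translating and passing to a subsequence, we may assume that one disc $D$ belongs to every $\mathcal D_R(o_j)$. Its stabilizer $H_D$ is a Fuchsian lattice. If the $o_j$ leave every bounded set modulo $H_D$, we may assume that they go out one of its cusps.

Put that cusp at $\infty$, with $z\mapsto z+1$ in $H_D$. The heights of the $o_j$ tend to infinity. At most two discs are half-planes. Every other disc is disjoint from its translate, and so has diameter at most one. Thus $\mathcal D_R(o_j)$ eventually has at most two elements, a contradiction. ∎

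**Proposition 3.2 (Blow-up).** *Let $\phi$ be a local map at $x$, and let $R>0$. For every $o\in X_R$ sufficiently close to $x$ in the closed ball, there is a Möbius transformation $\gamma_o$ with $\gamma_o(P)=P'$ and $\phi_*(D)=\gamma_o(D)$ for all $D\in\mathcal D_R(o)$.*

**Proof:** Suppose this fails for points $o_j\to x$. Choose $\alpha_j\in H$ so that the points $\alpha_j^{-1}(o_j)$ stay in a compact set. Along a subsequence, $\alpha_j\to x$ locally uniformly off a point $\zeta\in P$. So the domains of the maps $\phi\alpha_j$ exhaust $\widehat{\mathbb C}-\{\zeta\}$.

Choose Möbius transformations $\beta_j$ so that the maps $\psi_j=\beta_j^{-1}\phi\alpha_j$ fix three given points. A subsequence converges to a quasiconformal embedding, which extends over $\zeta$ to a quasiconformal homeomorphism $\psi$ of the sphere.

Take three discs of $P$ whose closures miss $\zeta$. Their images under $\psi_j$ are distinct discs of $\beta_j^{-1}(P')$, and they converge to nondegenerate round discs. By Proposition 3.1 for $P'$, the $\beta_j$ differ from elements of $H'$ by bounded factors. Changing the normalization and passing to a subsequence, we may take $\beta_j\in H'$.

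Now each $\psi_j$ maps $P$ into $P'$, and the complement of $P$ into that of $P'$, wherever it is defined. It follows that $\psi(P)=P'$. By (K1) and (K2), $\psi$ agrees on $P$ with a Möbius transformation $\gamma$. For a disc $D$ and a point $z\in D$, we have $\psi_j(z)\in\gamma(D)$ for large $j$. This says that $\phi_*(\alpha_jD)=\beta_j\gamma(D)$.

Only finitely many discs occur in the sets $\mathcal D_R(\alpha_j^{-1}o_j)$. So for large $j$ the transformation $\beta_j\gamma\alpha_j^{-1}$ has the property required at $o_j$, a contradiction. ∎

**Proposition 3.3 (Local rigidity).** *Let $\phi$ be a local map at $x$.*

1. *If $H$ is geometrically finite and $x$ is not parabolic, then near $x$ in $P$ the map $\phi$ agrees with a Möbius transformation carrying $P$ to $P'$.*
2. *Let $H$ be arbitrary, and let $x\in\partial D$ for a disc $D$. If $x$ is not a cusp of $H_D$, then $\phi$ agrees with such a transformation near $x$ in $\partial D$. If $x$ is a cusp, this holds on each side of $x$ separately.*

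**Proof:** Put $G=H$ in the first case and $G=H_D$ in the second. Remove from the hull of $\Lambda(G)$ an invariant family of small disjoint horoballs at the parabolic points. This leaves a set $Y$ with $Y/G$ compact.

By Section 2.4, we can choose $R$ so large that, for every $o\in Y$, the set $\mathcal D_{R-1}(o)$ has at least three discs and only the identity preserves each of them. Let $\mathcal N$ be a small neighborhood of $x$ in the closed ball. For $o\in Y\cap\mathcal N$, the transformation $\gamma_o$ of Proposition 3.2 exists and is unique. It takes the same value at points less than distance one apart. Hence it is constant on each component of $Y\cap\mathcal N$.

The hull meets each of the chosen horospheres in a plane, a strip or a line. So two points of $Y$ can be joined in $Y$ by following the geodesic between them and making detours along horospheres. In the ball, only finitely many of the horoballs exceed a given size. Consequently, if $x$ is not parabolic for $G$, all points of $Y$ sufficiently close to $x$ lie in one component of $Y\cap\mathcal N$. If $x$ is a cusp of $H_D$, the same holds on each side of $x$. Let $\gamma$ be the value of $\gamma_o$ on such a component.

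Let $z\in\Lambda(G)$ be close to $x$, and on the given side in the cusp case. Write $z=\lim g_j(o)$, with $o\in Y$ and $g_j\in G$. Along a subsequence, $g_j\to z$ locally uniformly off one point. Some $D'\in\mathcal D_R(o)$ has closure missing that point, so the discs $g_j(D')$ shrink to $z$. For large $j$ we have $\phi(g_jD')=\gamma(g_jD')$. Hence $\phi(z)=\gamma(z)$. ∎

### 3.2 Continuation along blocks

**Convention:** In this subsection, $\Gamma$ is as in Proposition 2.3, and $J$ is a Julia set. For each block we fix a quasiconformal map which makes it a packing.

**Notation:**

- An *isomorphism* of blocks is a homeomorphism which is Möbius in these round models. It is determined by its restriction to any nonempty open subset.
- A point of $\Lambda$ is *plain* if it lies in exactly one block and is not parabolic. All but countably many points of a block are plain.
- A *parametrization* is a map $u$ from a relatively open subset of $\Lambda$ to $J$ which is locally the restriction of a nonconstant quasiregular map $\tilde u$ with $\tilde u^{-1}(J)=\Lambda$ in its domain.
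- The map $u$ is *regular* at a point if $\tilde u$ can be taken injective there. The fibers of $u$ are countable, and so is the set of points where $u$ is not regular.

**Proposition 3.4 (Continuation).** *Let $u,v$ be parametrizations and $P,P'$ blocks.*

1. *Suppose that $u$ and $v$ are regular at plain points $x\in P$ and $y\in P'$ respectively, and that $u(x)=v(y)$. Then there is an isomorphism $\gamma:P\to P'$ with $\gamma(x)=y$ and $u=v\circ\gamma$ near $x$ in $P$.*
2. *Suppose in addition that $x$ lies in a solid set $W\subset P$ on which $u$ is defined, and that $v$ is defined at all but finitely many points of $P'$. Then $u=v\circ\gamma$ at every point of $W$ where the right side is defined.*

**Proof:**

**1:** The map $\phi=\tilde v^{-1}\tilde u$ is quasiconformal near $x$ and preserves $\Lambda$. It sends a small solid neighborhood of $x$ in $P$ to a solid set containing $y$. This set lies in a block, which must be $P'$ because $y$ is plain. The same reasoning applies to $\phi^{-1}$. So in the round models $\phi$ is a local map from $P$ to $P'$. Now apply Part 1 of Proposition 3.3, *Local rigidity*.

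**2:** Let $Z$ be the set of $z\in W$ such that $z$ and $\gamma(z)$ are plain, $u$ is regular at $z$, and $v$ is defined and regular at $\gamma(z)$. Since $W-Z$ is countable, $Z$ is connected and dense in $W$.

Let $Z_0$ be the set of points of $Z$ near which $u=v\circ\gamma$ holds in $P$. It is open in $Z$ and contains $x$. Suppose $z\in Z$ is a limit of points of $Z_0$. Then $u(z)=v(\gamma z)$. Part 1 gives an isomorphism $\gamma'$ with $\gamma'(z)=\gamma(z)$ and $u=v\circ\gamma'$ near $z$. As $v$ is injective near $\gamma(z)$, the maps $\gamma$ and $\gamma'$ agree near the points of $Z_0$ close to $z$. So $\gamma=\gamma'$ and $z\in Z_0$.

Thus $Z_0=Z$, and the assertion follows by continuity. ∎

**Remark:** If $u(W)\cap v(P')$ is uncountable, then points $x\in W$ and $y\in P'$ as in Part 1 exist. Indeed, only countably many common values come from points that are not plain or not regular.

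## 4 Proofs of the theorems

Throughout this section we suppose that $h:O\to O'$ is a local equivalence between $J=J(f)$ and $\Lambda$, and we seek a contradiction. Shrinking $O$, we assume $O'\ne\widehat{\mathbb C}$. Recall that every nonempty relatively open subset of $J$ is mapped onto $J$ by all sufficiently high iterates of $f$.

### 4.1 Proof of Theorem 1.2

Since carpets are solid, $\Lambda$ has blocks. The maps
$$u_n=f^n\circ h^{-1}:\Lambda\cap O'\to J,\qquad n\ge0,$$
are parametrizations.

**Case 1: $\Lambda$ is not itself a block.**

Take a block. There is a loxodromic element of $\Gamma$ whose repelling fixed point is outside this block and whose attracting fixed point is in $O'$. Applying a high power of it, we obtain a block $P\subset O'$. Put $Q_n=u_n(P)$, and let $\varepsilon$ be given by Proposition 2.1, *Small curves*. It suffices to prove the following:

> *Some nonempty relatively open subset of $P$ has diameter less than $\varepsilon$ under every $u_n$.*

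For such a subset contains a Jordan curve, namely a small circle of the round model. The image of this curve under $h^{-1}$ contradicts Proposition 2.1.

*(a) Suppose $Q_n\cap Q_{n+m}$ is uncountable for some $n\ge0$ and $m\ge1$.* By Proposition 3.4, *Continuation*, there is an automorphism $\gamma$ of $P$ with $u_{n+m}=u_n\circ\gamma$ on $P$. It follows that
$$u_{n+jm+r}=u_{n+r}\circ\gamma^j\qquad(j\ge0,\ 0\le r<m).$$
The positive powers of a Möbius transformation are equicontinuous at every point, with at most one exception. So the family of all the $u_k$ is equicontinuous at some point of $P$. This gives the required subset.

*(b) Suppose the $Q_n$ have pairwise countable intersections.* We show that $\operatorname{diam}Q_n\to0$. This suffices, since the finitely many remaining maps $u_n$ are continuous.

Choose a compact set $K\subset\Lambda\cap O'$ and an integer $N$ with $u_N(K)=J$. Let $\delta>0$ be less than the distance from $K$ to the complement of $O'$.

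For each $n$, choose a plain point $y_n\in P$ at which $u_n$ is regular. Avoiding countably many further points, we may require that every point of $u_N^{-1}(u_n(y_n))$ be regular for $u_N$, not parabolic, and in at most one block. Choose $x_n\in K$ with $u_N(x_n)=u_n(y_n)$. The local homeomorphism $\tilde u_N^{-1}\tilde u_n$ sends a solid neighborhood of $y_n$ to a solid set containing $x_n$. So $x_n$ is a plain point of some block $P_n$. By Part 1 of Proposition 3.4, $u_N$ maps a neighborhood of $x_n$ in $P_n$ into $Q_n$.

Suppose that $\operatorname{diam}Q_n$ is bounded below for infinitely many $n$, and consider only these $n$. If $\operatorname{diam}P_n<\delta$, then $P_n\subset O'$, and Part 2 of Proposition 3.4 gives $u_N(P_n)=Q_n$. By uniform continuity of $u_N$ on the closed $\delta$-neighborhood of $K$, the diameters of the $P_n$ are therefore bounded below. By Property 4 of Proposition 2.3, *Blocks*, infinitely many of the $P_n$ equal one block $P_*$.

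Write $P_*$ as a finite union of solid sets of diameter less than $\delta/2$. For each $n$ with $P_n=P_*$, one of these sets, $W$, has uncountable intersection with a small neighborhood of $x_n$ in $P_*$. Then $W\subset O'$, and $u_N(W)\cap Q_n$ is uncountable. Proposition 3.4 gives $u_N(W)\subset Q_n$.

The same $W$ occurs for two different values of $n$. Since $u_N(W)$ is uncountable, this contradicts the hypothesis of (b). Case 1 is proved.

**Case 2: $\Lambda$ is a block.**

Passing to the round model, we may assume that $\Lambda$ is a packing. Choose a repelling periodic point $p\in O$, of period $m$. Let $\psi$ be the branch of $f^{-m}$ fixing $p$. Put $x=h(p)$ and $\phi=h\psi h^{-1}$. Then $\phi$ is a local map at $x$.

We first check that $x$ is not parabolic. On a small disc about $x$, the maps $\phi^k$ are uniformly quasisymmetric and converge to $x$. Apply them to three discs of $\Lambda$ near $x$. The three images have comparable diameters $r_k\to0$, and lie within $O(r_k)$ of $x$. So the geodesic ray to $x$ meets some fixed $X_R$ arbitrarily close to $x$. By Proposition 3.1, *Three planes*, it does not go out a cusp.

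By Proposition 3.3, $\phi$ agrees near $x$ in $\Lambda$ with some $g\in\operatorname{Aut}(\Lambda)$. Since $\phi^k\to x$ uniformly near $x$, the element $g$ is loxodromic with attracting fixed point $x$. Let $a\in\Lambda$ be its repelling fixed point. Choose a small round disc $B\ni x$ with $g(B)\subset B$. Then $u_m\circ g=u_0$ on $\Lambda\cap B$. Hence the formulas
$$L=u_{mk}\circ g^k\quad\text{on }\Lambda\cap g^{-k}(B),\qquad k\ge0,$$
define a single parametrization $L:\Lambda-\{a\}\to J$.

This map is injective near $x$, and it satisfies $L\circ g^{-1}=f^m\circ L$. It follows that $L$ takes every value of $J$ in every neighborhood of $a$. In particular, $L$ has no limit at $a$. It also follows that there are distinct plain regular points $z,z'$ with $L(z)=L(z')$.

Apply Proposition 3.4 with $u=v=L$ and $W=\Lambda-\{a\}$. We obtain $\gamma\in\operatorname{Aut}(\Lambda)$ with $\gamma(z)=z'$, and with $L=L\circ\gamma$ wherever both sides are defined. If $\gamma(a)\ne a$, this identity would give $L$ a limit at $a$. So $\gamma(a)=a$.

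In a discrete group, an element which fixes one fixed point of a loxodromic also fixes the other. Thus $\gamma(x)=x$. Since $L$ is injective near $x$, the map $\gamma$ is the identity. Hence $z=z'$, a contradiction. ∎

**Proof of Corollary 1.3:** Run the cutting process in the proof of Proposition 2.3. It terminates, by Step 2 of that proof. A non-elementary terminal subgroup would have a carpet as its limit set, by (K6), contrary to Theorem 1.2. So all terminal subgroups are elementary.

Each cut splits a hyperbolic group over a trivial or cyclic subgroup. Carrasco and Mackay [CM, Theorem 1.1] show that, for such a splitting, the Ahlfors regular conformal dimension of the boundary is at most the maximum of $1$ and the conformal dimensions for the vertex groups. The corollary follows by induction. ∎

### 4.2 Proof of Theorem 1.1

The group may now be geometrically infinite, so we work along a single Jordan curve. By Proposition 2.2, *Round carpets*, we may assume that $\Lambda$ is a packing whose discs have disjoint closures.

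Choose a disc $D$ with $\overline D\subset O'$. Then $V=h^{-1}(D)$ is a Fatou component. By Sullivan's theorem, $U=f^n(V)$ is periodic for some $n$. Let $m$ be its period.

**Step 1.** *The curve $\partial U$ is a quasicircle, and no point of it lies on the boundary of another Fatou component. The maps $f^n$ and $f^{n+m}$ are coverings from $\partial V$ to $\partial U$.*

Let $x\in\partial V$. Near $x$, the Fatou set consists of $V$ and of small components whose closures miss $x$.

Suppose $x$ is a critical point of an iterate of $f$. Then that iterate has a nontrivial local deck transformation at $x$, which has finite order and preserves $J$. It must preserve $V$ near $x$, and so it preserves each of the two arcs of $\partial V$ ending at $x$. A finite order homeomorphism of such an arc is the identity, which is a contradiction. So no iterate has a critical point on $\partial V$.

The set $f^{-n}(U)$ has finitely many components, and only $V$ has $x$ on its boundary. Hence $f^n$ maps a small neighborhood of $x$ conformally, carrying $V$ exactly to $U$ and $J$ exactly to $J$. The same holds for $f^{n+m}$. Since $f^n(\partial V)=\partial U$, all the assertions follow.

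**Step 2.** *The return map on $\partial U$ lifts to a piecewise Möbius map of $\partial D$.*

The covering $f^{n+m}:\partial V\to\partial U$ lifts through $f^n$ to a covering $\Phi:\partial V\to\partial V$. Thus $f^n\circ\Phi=f^m\circ f^n$. Near each point, $\Phi$ is the restriction of a conformal map preserving $J$. So $\phi=h\Phi h^{-1}$ is a covering of $\partial D$ which is locally the restriction of local maps of $\Lambda$.

Let $A$ be the stabilizer of $D$ in $\operatorname{Aut}(\Lambda)$. It is a Fuchsian lattice. By Part 2 of Proposition 3.3, *Local rigidity*, finitely many cusps of $A$ cut $\partial D$ into arcs, on each of which $\phi$ is an element of $A$. Two adjacent elements differ by an element fixing a cusp, which is parabolic or trivial. So they have the same derivative there.

Take $D$ to be the unit disc. We have shown that $\phi$ is $C^1$, that $\log|\phi'|$ is Lipschitz, and that $\phi$ maps cusps to cusps.

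If $A$ has cusps, choose an invariant family of disjoint horodiscs. Write the one at the cusp $x$ as
$$\Big\{z:\ \frac{1-|z|^2}{|z-x|^2}>\frac1{s(x)}\Big\}.$$
Then $s(\gamma x)=|\gamma'(x)|\,s(x)$ for $\gamma\in A$. Consequently
$$s(\phi^jx)=|(\phi^j)'(x)|\,s(x)\qquad(j\ge0).\tag{$*$}$$
Since the horodiscs are disjoint, only finitely many cusps have $s$ above any given positive number.

**Step 3.** *No type of periodic component is possible for $U$.*

Since $U$ is a Jordan domain, it is a parabolic basin, an attracting basin (possibly superattracting), or a Siegel disc.

*Parabolic.* Let $y\in\partial U$ be the parabolic point. Different attracting directions at $y$ have different immediate basins. By Step 1 there is only one such direction, and hence only one repelling direction. Both arcs of $\partial U$ at $y$ are tangent to the repelling direction. This cannot happen on a quasicircle.

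*Attracting.* The degree of $\phi$ is at least two. So $\phi$ is not a single Möbius transformation, and $A$ has a cusp $x$.

The map $f^m|_U$ is conformally conjugate to a Blaschke product which is uniformly expanding on the circle. The Riemann map of the quasidisc $U$ is bi-Hölder on the boundary, and $h$ is locally bi-Hölder. Hence the inverse branches of $\phi^j$ shrink arcs of a fixed small length at a uniform exponential rate. Since $\log|\phi'|$ is Lipschitz, these branches have bounded distortion. It follows that $|(\phi^j)'(x)|\to\infty$. This contradicts $(*)$, because $s$ is bounded.

*Siegel.* Now $\phi$ is a homeomorphism without periodic points. Every element of $A$ has a periodic point on the circle, so again $A$ has a cusp $x$. Denjoy's inequality [MS, Chapter I] gives
$$|(\phi^q)'(x)|\ge e^{-\operatorname{Var}\log|\phi'|}$$
for each denominator $q$ of the convergents to the rotation number. By $(*)$, the function $s$ is bounded below on the infinitely many distinct cusps $\phi^q(x)$. This is impossible. ∎

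## 5 Examples

### 5.1 Limit sets covered by the theorems

Let $N$ be a compact hyperbolic 3-manifold with totally geodesic boundary. Its limit set is a carpet.

Glue two copies of $N$ along an annular neighborhood of an essential simple closed boundary curve. The resulting manifold is uniformized by a convex cocompact group. Its limit set is connected and has cut pairs, so it is not a carpet. The blocks are the translates of the two original carpets, and Case 1 of Section 4.1 applies.

Alternatively, pinch a simple closed curve on $\partial N$ to a cusp. The limit set becomes a packing with tangent discs, and it is a single block. The proof of Theorem 1.2 uses only that $\Lambda$ contains a solid set, so Case 2 applies.

If $\partial N$ has two components, make one of the two ends degenerate without introducing parabolics. The components of the domain of discontinuity remain quasidiscs with disjoint closures. The limit set is thus a carpet, the group is geometrically infinite, and Theorem 1.1 applies.

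### 5.2 The known exceptions

Suppose a carpet lies in a nowhere dense set $\Lambda$. Two complementary components of $\Lambda$ whose closures touch must lie in the same complementary component of the carpet. So if any two components of $\widehat{\mathbb C}-\Lambda$ are joined by a finite chain of touching components, then $\Lambda$ contains no carpet.

The basilicas of [LMM] and the gaskets of [LN] have this property. These examples show that the carpet hypothesis in Theorem 1.2 cannot be dropped.
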